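# Free boundary Willmore minimizers for every area below the width

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alessandroni and Kuwert constructed area-constrained Willmore disks meeting the boundary of a domain orthogonally, for sufficiently small area. For strictly convex domains we remove the smallness assumption. A smooth embedded minimizer, among all topological types, exists for every area below the least area of a free boundary minimal surface. For arbitrary smooth domains and small area, we show that the minimizers are Alessandroni–Kuwert disks, and so are all mean convex critical points of bounded energy.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded domain with $C^\infty$ boundary $S$. Let $n$ be the outer normal of $S$, $h^S$ its second fundamental form (positive for a ball), and $H^S=\operatorname{tr}h^S$.

Let $\mathcal M$ be the class of smooth immersions $f:\Sigma\to\mathbb R^3$ of compact surfaces of any topological type, with $f(\partial\Sigma)\subset S$ and outer conormal $n\circ f$. Let $\mathcal E\subset\mathcal M$ consist of the embedded surfaces $\Sigma\subset\overline\Omega$ with $\Sigma\cap S=\partial\Sigma$.

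We write $|\Sigma|$ for area, $L$ for boundary length, $\nu$ for the unit normal and $A$ for the second fundamental form. We put $H=\operatorname{tr}A$ and $\mathcal W=\frac14\int H^2$. By [AK], critical points of $\mathcal W$ in $\mathcal M$ with prescribed area solve

$$\Delta H+|A^\circ|^2H=\alpha H\ \text{ in }\Sigma,\qquad \partial_nH=h^S(\nu,\nu)H\ \text{ on }\partial\Sigma. \tag{1}$$

### Previous results

- Alessandroni and Kuwert [AK] found at least two disk-type solutions of (1) for each sufficiently small area $2\pi\lambda^2$. They belong to a family of almost round half-spheres $\phi^{\xi,\lambda}$, $\xi\in S$, and correspond to critical points of $\overline{\mathcal W}(\xi,\lambda)=\mathcal W(\phi^{\xi,\lambda})$ in $\xi$.
- Metsch [Me] studied the flow of such half-spheres and foliations by them.
- Gao, Wang and Zhu [GWZ] recently obtained, again for small area, weak minimizers among $W^{2,2}$ branched conformal disks. They showed that these concentrate near the maxima of $H^S$.
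- Kuwert and Lamm [KL] proved boundary regularity for a planar support. Dall'Acqua, Rupp, Schätzle and Schlierf [DRSS] proved stability results near given solutions.

To my knowledge, the existing existence theorems for this problem with prescribed area on a curved support all require small area.

### New results

Put

$$\beta(a)=\inf\{\mathcal W(\Sigma):\Sigma\in\mathcal E,\ |\Sigma|=a\},\qquad a_*=\inf\{|\Sigma|:\Sigma\in\mathcal E,\ H\equiv0\}.$$

**Theorem A.** *Let $\Omega$ be convex, with principal curvatures in $[\kappa_-,\kappa_+]$, where $\kappa_->0$.*

1. *For **every** $a\in(0,a_*)$ the infimum $\beta(a)$ is attained. Every minimizer is connected, has nowhere vanishing mean curvature, and solves (1) with $\alpha>0$.*
2. *The function $\beta$ is a strictly decreasing homeomorphism of $(0,a_*)$ onto $(0,2\pi)$.*
3. *All minimizers are disks, except for $a$ in a measurable set $\mathcal N$ which is bounded away from $0$ and satisfies*
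$$\int_{\mathcal N}\frac{da}{a}\le\max\Big\{1,\frac{2\kappa_+}{3\kappa_-}\Big\}.$$
*If $\Omega=-\Omega$, there are at least two minimizing disks for each $a\notin\mathcal N$. For the unit ball, $a_*=\pi$ and one can take $\mathcal N=\emptyset$.*

Here $a_*$ equals the min-max width of $\Omega$. In particular, it is at least the least area needed to bisect the volume of $\Omega$. The interval in part 1 is maximal, because at $a=a_*$ the minimizers are minimal surfaces.

**Theorem B.** *Let $\Omega$ be any smooth bounded domain.*

1. *For each $\Lambda$ there is $\lambda_\Lambda>0$ with the following property. Let $f\in\mathcal M$ be a connected two-sided solution of (1) with nonempty boundary, $H\ge0$, $\mathcal W\le\Lambda$, and area $2\pi\lambda^2$, where $\lambda\le\lambda_\Lambda$. Then $f$ is a reparametrization of $\phi^{\xi,\lambda}$ for a critical point $\xi$ of $\overline{\mathcal W}(\cdot,\lambda)$.*
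2. *For small $\lambda$, the infimum of $\mathcal W$ over all $f\in\mathcal M$ of area $2\pi\lambda^2$ is attained. The minimizers are exactly the disks $\phi^{\xi,\lambda}$ for which $\xi$ minimizes $\overline{\mathcal W}(\cdot,\lambda)$.*

For a general convex domain, Theorem A gives one solution for each area. I do not prove that a second one always exists, or that $\mathcal N$ can always be taken empty.

### Method

We minimize under the inequality constraint $|\Sigma|\le a$ and replace each competitor by a local outward minimizing hull. This lowers both area and energy, as in Huisken–Ilmanen [HI], and makes $H\ge0$. Dividing the Euler–Lagrange equation by $H$, as in Lamm–Metzger–Schulze [LMS], gives a stability inequality. From it we derive curvature estimates that need no genus bound. The use of one-sided minimization for compactness follows White [Wh1].

## 2. Preliminaries

We use standard linear elliptic theory [GT] and the basic theory of sets of finite perimeter. Perimeter relative to $\Omega$ is denoted by $P$.

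### 2.1. Results of Alessandroni and Kuwert

The disks $\phi^{\xi,\lambda}$ are defined for $\xi\in S$ and $0<\lambda\le\lambda_0$. They are of class $C^{4,\gamma}$, meet $S$ orthogonally, and have area $2\pi\lambda^2$. We use the following facts from [AK] (Lemma 6, Proposition 1, Theorem 2 and Section 3 of the arXiv version).

**(AK1)** $\overline{\mathcal W}$ extends to a $C^1$ function on $S\times[0,\lambda_0]$, and $\overline{\mathcal W}(\xi,\lambda)=2\pi-\pi H^S(\xi)\lambda+O(\lambda^2)$.

**(AK2)** $\phi^{\xi,\lambda}$ solves (1) if and only if $\xi$ is critical for $\overline{\mathcal W}(\cdot,\lambda)$.

**(AK3)** Consider a solution of (1) with area $2\pi\lambda^2$, whose centroid has nearest point $\xi$ on $S$. Flatten $S$ by the graph chart at $\xi$ and dilate by $1/\lambda$. If the solution becomes a radial graph over the unit half-sphere with sufficiently small $C^{4,\gamma}$ norm, then it is $\phi^{\xi,\lambda}$.

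### 2.2. Sets and doubling

Let $\mathcal C$ be the class of open sets $E\subset\Omega$ for which $\Sigma=\Sigma_E=\overline{\partial E\cap\Omega}$ is a nonempty compact embedded $W^{2,4}$ surface with these properties: $\Sigma\cap S=\partial\Sigma$, the intersection is orthogonal, and $E$ lies locally on one side of $\Sigma$. We let $\nu$ point out of $E$ and take $H=\operatorname{div}_\Sigma\nu$. If $\Omega$ is convex, every surface in $\mathcal E$ bounds a set in $\mathcal C$.

Let $M$ be the double of $\overline\Omega$, with the smooth structure given by the Fermi coordinates $(y,s)\mapsto y-s\,n(y)$. Let $\sigma$ be the reflection of $M$. The doubled metric is Lipschitz, and smooth on each half. Hats denote doubles.

For $E\in\mathcal C$, orthogonality makes $\hat\Sigma$ a closed $W^{2,4}$ surface. Choose a smooth $\sigma$-invariant surface $\hat\Gamma$ that is $C^1$-close to $\hat\Sigma$, and flow it along a smooth invariant transversal vector field. This represents $\hat\Sigma$ as the graph of an invariant function $u\in W^{2,4}(\hat\Gamma)$. On the half $\Gamma$, invariance is a homogeneous Neumann condition. The area element is $J(x,u,\nabla u)$, and

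$$H=-a^{ij}(x,u,\nabla u)\nabla^2_{ij}u+b(x,u,\nabla u). \tag{2}$$

The functions $a^{ij},b,J$ are smooth on each half. Across $\partial\Gamma$, the functions $a^{ij}$ and $J$ are Lipschitz and $b$ is bounded. The matrix $(a^{ij})$ is positive definite.

Nearby invariant functions give sets in $\mathcal C$. In particular, every member of $\mathcal C$ is a $W^{2,4}$ limit of smooth ones. Flows of smooth invariant vector fields on $M$ preserve $\mathcal C$.

For $\xi\in S$, let $X_\xi=y\cdot\partial_y+s\partial_s$ be the dilation field in Fermi coordinates centered at $\xi$. Its local flow preserves $S$ and orthogonality to $S$. Near $\xi$,

$$X_\xi=x-\xi+Y,\qquad |DY|\le C|x-\xi|,\qquad |D^2Y|\le C. \tag{3}$$

### 2.3. Integral inequalities

Let $f$ be a $W^{2,4}$ immersion with the boundary conditions of $\mathcal M$. Apply the divergence theorem to $\zeta$ times a compactly supported extension of $n$. For $\zeta\ge0$ this gives

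$$\int_{\partial\Sigma}\zeta\le C\int_\Sigma\big(|\nabla\zeta|+(1+|H|)\zeta\big). \tag{4}$$

For connected $\Sigma$, Miura [Mi] proved $\operatorname{diam}f(\Sigma)\le C(\int|H|+L)$. Hence

$$L+\operatorname{diam}f(\Sigma)\le C\big(|\Sigma|+\sqrt{|\Sigma|\,\mathcal W}\big). \tag{5}$$

For $z\in\mathbb R^3$, let $\Theta(z)$ count the preimages of $z$, with weight $\frac12$ for boundary points. We have the Li–Yau type inequality (compare [V])

$$4\pi\Theta(z)\le\mathcal W+2\int_{\partial\Sigma}k_z,\qquad k_z(x)=\frac{\langle x-z,n(x)\rangle}{|x-z|^2}. \tag{6}$$

To see this, apply the divergence theorem to $X=(x-z)/\max(|x-z|,r)^2$. Its tangential divergence is $2/r^2$ in $B_r(z)$ and $2\langle X,\nu\rangle^2$ outside. Use $H\langle X,\nu\rangle-2\langle X,\nu\rangle^2\le H^2/8$ and let $r\to0$.

In particular, closed surfaces have $\mathcal W\ge4\pi$. For $z\in S$ we have $2k_z\le C_0$ on $S$, with $C_0=C_0(\Omega)$. So every component satisfies

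$$\mathcal W+C_0L\ge2\pi. \tag{7}$$

In the setting of Theorem A, Blaschke's rolling theorems allow $C_0=\kappa_+$ and give

$$\langle x-z,n(x)\rangle\ge\tfrac12\kappa_-|x-z|^2\qquad(x\in S,\ z\in\overline\Omega). \tag{8}$$

**Lemma 1.** *If $\mathcal W(f)\le3\pi$ and the area is sufficiently small, then $\Sigma$ is connected and $f$ is an embedding onto $\Sigma_E$ for some $E\in\mathcal C$.*

*Proof.* By (5) and (7), $\Sigma$ is connected and has nonempty boundary, and both $L$ and the diameter are small. By (6), $\Theta<1$ on $S$. So $f$ is injective on $\partial\Sigma$, and the interior of $\Sigma$ avoids $S$ and lies in $\Omega$.

Let $z=y-s\,n(y)$ be an interior image point, and put $z'=y+s\,n(y)$. For $x\in S$ and $r=|x-y|$, the denominators of $k_z$ and $k_{z'}$ are both $r^2+s^2+O(sr^2)$. Their numerators are $\pm s\langle n(y),n(x)\rangle+O(r^2)$. Thus $k_z+k_{z'}\le C$. Adding (6) at $z$ and $z'$ gives $4\pi\Theta(z)\le6\pi+CL<8\pi$, so $f$ is an embedding.

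Its double lies in a coordinate ball of $M$ and therefore bounds an invariant region. ∎

### 2.4. Standing assumptions

Let $\omega$ be the first width of $\Omega$. This is the infimum of the maximal mass over one-sweepouts by relative mod 2 cycles that are flat-continuous and have no concentration of mass.

By [GLWZ, Proposition 7.3], $\omega$ is a finite sum, with positive integer multiplicities, of areas of smooth almost properly embedded free boundary minimal surfaces. If $\Omega$ is strictly convex, these surfaces lie in $\mathcal E$ by the maximum principle.

In Sections 3–6 we fix $t>0$ and assume one of the following.

- **(C)** $\Omega$ is as in Theorem A, and $t<\omega$.
- **(S)** $\Omega$ is arbitrary, and $t$ is sufficiently small.

For $\varepsilon\in[0,1]$ and $0<a<t$, set

$$G(H)=\tfrac14H^2+\varepsilon H^4,\qquad\mathcal W_\varepsilon(E)=\int_{\Sigma_E}G(H),$$

$$m_\varepsilon(a)=\inf\{\mathcal W_\varepsilon(E):E\in\mathcal C,\ P(E)\le a\}.$$

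Then $m_\varepsilon(a)\downarrow m_0(a)$ as $\varepsilon\downarrow0$. Since $\max H^S>0$, (AK1) and Lemma 1 give

$$m_0(a)<2\pi. \tag{9}$$

## 3. A local hull

Call $E$ **$\delta$-outward minimizing** if $P(E)\le P(F)$ whenever $E\subset F\subset\Omega$ and $\operatorname{vol}(F\setminus E)<\delta$. Suppose $E\in\mathcal C$ has this property. Comparison with outward variations, with $\Omega$, and with $E\cup(B_r\cap\Omega)$ gives

$$H\ge0,\qquad\operatorname{vol}(\Omega\setminus E)\ge\delta,\qquad|\Sigma\cap B_r|\le4\pi r^2\quad(r\le r_0(\delta)). \tag{10}$$

The double $\hat E$ is $\delta$-outward minimizing in $M$, as one sees by splitting a competitor into its two halves.

Minimizing perimeter over all supersets of $E$ would give $\Omega$ itself. The next lemma lets us avoid this.

Let $\mathcal X=\{E\subset\Omega:P(E)\le t\}$, which is compact in $L^1$. Write $E\sim E'$ if the two sets are joined by a finite chain in $\mathcal X$ with consecutive $L^1$ distances less than $\delta$. The equivalence classes are compact, and complementation preserves the relation.

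**Lemma 2.** *For sufficiently small $\delta>0$, we have $\emptyset\not\sim\Omega$.*

*Proof.* In case (S), the relative isoperimetric inequality shows that no set in $\mathcal X$ has volume fraction in $[\frac13,\frac23]$. This proves the claim.

In case (C), we interpolate by a device of Falconer [F] and Chambers–Liokumovich [CL]. Let $E,E'\in\mathcal X$, and suppose $U=E\triangle E'$ has volume less than $\delta$. Put $h_e(\tau)=\mathcal H^2(U\cap\{x\cdot e=\tau\})$. The Fourier slice formula and Plancherel's theorem give

$$\int_{\mathbb S^2}\|h_e'\|_{L^2}^2\,de=c\operatorname{vol}(U).$$

So for some direction $e$ we have $h_e\le C\sqrt\delta$ almost everywhere.

Let $D$ minimize $P$ among sets between $E\cap E'$ and $E\cup E'$. Let $E_\tau$ agree with $D$ on $\{x\cdot e<\tau\}$ and with $E$ elsewhere. Let $\tilde E_\tau$ be the opposite combination. For almost every $\tau$,

$$P(E_\tau)+P(\tilde E_\tau)\le P(E)+P(D)+2h_e(\tau),\qquad P(\tilde E_\tau)\ge P(D).$$

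Hence $P(E_\tau)\le t+C\sqrt\delta$, and by lower semicontinuity this holds for all $\tau$. Also $P(E_\tau;B_r)\le P(E;B_r)+P(D;B_r)+\pi r^2$, so mass does not concentrate. This path joins $E$ to $D$, and we join $D$ to $E'$ in the same way.

If $\emptyset\sim\Omega$, concatenation gives an $L^1$-continuous path from $\emptyset$ to $\Omega$. Its relative boundaries form a one-sweepout. So $\omega\le t+C\sqrt\delta$, which is false for small $\delta$. ∎

Fix such a $\delta$. It depends only on $\Omega$ and $t$.

**Lemma 3.** *Let $E\in\mathcal C$ be smooth, with $P(E)\le t$. After possibly replacing $E$ by $\Omega\setminus\overline E$, there is a $\delta$-outward minimizing $F\in\mathcal C$ with*

$$P(F)\le P(E),\qquad\mathcal W_\varepsilon(F)\le\int_{\Sigma_E}G(H_+),\qquad H_+=\max(H,0).$$

*Proof.* By Lemma 2, we may assume $E\not\sim\Omega$. Let $F$ minimize $P$ among sets containing $E$ and equivalent to $E$. Then $F\ne\emptyset,\Omega$, and

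$$P(F)\le P(F')\quad\text{whenever }F'\supset E\text{ and }\operatorname{vol}(F'\triangle F)<\delta. \tag{11}$$

Indeed, a set violating (11) would lie in $\mathcal X$ and be equivalent to $F$. In particular, $F$ is $\delta$-outward minimizing.

By orthogonality, the normal of $\Sigma_E$ extends to a smooth field $Z$ tangent to $S$ with $|Z|\le1$. For any $F'$,

$$P(E)-P(E\cap F')\le\int_{E\setminus F'}\operatorname{div}Z\le C_E\operatorname{vol}(E\setminus F').$$

If $\operatorname{vol}(F'\triangle F)<\delta$, then (11) and submodularity of perimeter give

$$P(F)\le P(F'\cup E)\le P(F')+C_E\operatorname{vol}(F'\triangle F).$$

Splitting competitors into halves, we see that $\hat F$ almost minimizes perimeter in $M$.

In coordinates, this perimeter is $\int\langle\mathsf A(x)\nu,\nu\rangle^{1/2}$ with $\mathsf A$ Lipschitz and positive definite. In dimension at most seven, almost-minimizers of such energies have $C^{1,\gamma}$ boundary without singular points [Si, Theorem 1.1]. At a point of $S$, the tangent plane of $\partial\hat F$ is $\sigma$-invariant. It cannot be $TS$, since $\sigma$ preserves $\hat F$. So it is orthogonal to $S$.

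Represent $\partial\hat F$ as a graph $u$ as in §2.2. Almost-minimality says that its weak mean curvature is bounded. Difference quotients give $u\in W^{2,2}$, and then (2) gives $u\in W^{2,\ell}$ for all $\ell<\infty$. Thus $F\in\mathcal C$.

By (11), $H_F=0$ on $\Sigma_F\setminus\Sigma_E$. On $\Sigma_F\cap\Sigma_E$ the outer normals agree, and the second derivatives of the graph functions agree almost everywhere. So $0\le H_F=H_E$ almost everywhere there. The energy inequality follows. ∎

The next fact is essentially known [Wa]. We include the short proof.

**Corollary 4.** *For $\Omega$ as in Theorem A, $a_*=\omega$, and $a_*$ is attained.*

*Proof.* Suppose a minimal surface in $\mathcal E$ had area less than $\omega$. Lemma 3 would give a $\delta$-outward minimizing set with $H\equiv0$, whose boundary is then smooth. Its second variation of area with outward speed $1$ is $-\int|A|^2-\int_{\partial\Sigma}h^S(\nu,\nu)<0$, a contradiction. So $a_*\ge\omega$. The result quoted in §2.4 gives equality and attainment. ∎

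Consequently, **no minimal surface in $\mathcal E$ has area at most $t$**. In case (S) this follows from (5) and (7).

## 4. Compactness

**Lemma 5.** *Let $E_k\in\mathcal C$ be $\delta$-outward minimizing, with $P(E_k)\le t$, $\mathcal W(\Sigma_k)\le3\pi$ and $\sup_k\int H^4<\infty$. Then a subsequence of the surfaces converges in $C^1$, and weakly in $W^{2,4}$, to $\Sigma_E$ for a $\delta$-outward minimizing $E\in\mathcal C$. The areas converge, and each $\mathcal W_\varepsilon$ is lower semicontinuous along the subsequence.*

*Proof.* **Step 1: a uniform graph radius.** Fix a small $\eta>0$. Let $\rho_k$ be the least intrinsic distance between points of $\Sigma_k$ whose normals differ by at least $\eta$. Suppose that $\rho_k\to0$ along a subsequence. Dilate $\hat\Sigma_k$ by $1/\rho_k$ about one point of an extremal pair, in a chart where the metric is Euclidean at that point.

The rescaled metrics converge to the Euclidean metric in $C^{0,1}_{\rm loc}$. Intrinsic balls of a fixed radius are graphs of slope at most $C\eta$. This also holds across $S$, by orthogonality. The rescaled mean curvatures tend to zero in $L^4$. For small $\eta$, the leading coefficients of the mean curvature operator are close to constants, so we have uniform local $W^{2,4}$ estimates.

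We patch the graphs as in Langer's compactness theorem [La]. This gives parametrizations $f_k$, injective on each compact set for large $k$, which converge in $C^1_{\rm loc}$ to a complete connected two-sided minimal immersion $f$. Its normal $\nu$ is nonconstant, by the choice of base points.

We claim that $f$ is stable. Let $\varphi\ge0$ be smooth with compact support, and let $\tau>0$ be small. For large $k$, the map $(x,r)\mapsto f_k(x)+r\nu(x)$ is a local diffeomorphism near $\{x\in\operatorname{spt}\varphi,\ 0\le r\le\tau\varphi(x)\}$. Add the image of this set to the closure of the rescaled $\hat E_k$.

Points of $f_k(\{\varphi>0\})$ become interior points. All new boundary points lie in $(f_k+\tau\varphi\nu)(\{\varphi>0\})$. So outward minimization shows that the area of $f_k+\tau\varphi\nu$ on $\{\varphi>0\}$ is at least that of $f_k$.

Let $k\to\infty$ and then $\tau\to0$. The second variation of $f$ is nonnegative on nonnegative functions, and hence on all functions. A complete two-sided stable minimal surface in $\mathbb R^3$ is a plane [FS]. This is a contradiction.

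Thus $\inf\rho_k>0$. The graph estimates and the area bound give subsequential convergence to a $W^{2,4}$ immersion $f$ of a compact surface into $\overline\Omega$. It is orthogonal to $S$ along its boundary and has $H\ge0$. Areas converge, and $\mathcal W_\varepsilon$ is lower semicontinuous because $G$ is convex.

**Step 2: embeddedness.** In case (S), apply Lemma 1.

In case (C), suppose that $\hat f$ has at least two sheets through a point $z\in M$. This includes the case of an interior point of $f$ touching $S$. The sheets are limits of disjoint graphs, so they are ordered and tangent at $z$.

The region between two adjacent approximating sheets cannot lie outside $\hat E_k$. Otherwise, filling it over a disk of radius $r$ would remove area at least $cr^2$. The added lateral area would be only $o(r^2)$ in the limit $k\to\infty$. Since inside and outside alternate, there are exactly two sheets, with $\hat E_k$ between them.

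Suppose first that $z\in S$ and the sheets are tangent to $S$. Then they are mirror images $s=\pm u(y)$, with $u\ge0$ and $u(z)=0$. The mean curvature of $S$ with respect to $-n$ is $-H^S<0$. So $H\ge0$ gives $a^{ij}\nabla^2_{ij}u<0$ near an interior minimum of $u$. This contradicts the strong maximum principle [GT, Theorem 9.6].

Otherwise write the sheets as graphs $u^-\le u^+$. If $z\in S$, take $s$ as one of the independent variables. Both sheets have $H\ge0$ for the normal pointing away from the region between them. So $u^+-u^-$ is a nonnegative supersolution of a linear divergence-form equation with bounded coefficients, and it vanishes at a point. By the weak Harnack inequality, the sheets coincide near $z$. They are then minimal there.

It follows that the points with multiple image form an open and closed subset of the domain of $f$. Their image is a minimal surface in $\mathcal E$ of area at most $t$, which is impossible. Hence $\hat f$ is an embedding, and $E_k\to E\in\mathcal C$.

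**Step 3: outward minimization.** Let $F\supset E$ with $\operatorname{vol}(F\setminus E)<\delta$. For large $k$ we have $P(E_k)\le P(E_k\cup F)$. Submodularity gives $P(E_k\cap F)\le P(F)$, and in the limit $P(E)\le P(F)$. ∎

**Consequence.** If $\varepsilon>0$ and $m_\varepsilon(a)<2\pi$, then $m_\varepsilon(a)$ is attained by a $\delta$-outward minimizing set. Indeed, approximate a minimizing sequence by smooth sets of perimeter at most $a+o(1)<t$. Then apply Lemmas 3 and 5.

## 5. Regularity of minimizers

**Lemma 6.** *Let $E\in\mathcal C$ attain $m_\varepsilon(a)<2\pi$, with $H\ge0$. If $\varepsilon=0$, assume also that $H$ is bounded. Then $\Sigma$ is smooth up to the boundary and connected, $\partial\Sigma\neq\emptyset$, and $H>0$. The function $p=G'(H)=\frac12H+4\varepsilon H^3$ solves*

$$\Delta p+|A^\circ|^2p+\varepsilon H^5=\mu H,\qquad\partial_np=h^S(\nu,\nu)p, \tag{12}$$

*where $\mu\ge0$, and $\mu=0$ if $|\Sigma|<a$.*

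*Proof.* No component of $\Sigma$ is minimal, and none is closed. In case (C), each component bounds a set in $\mathcal C$, so minimality forces connectedness. In case (S), use Lemma 1.

Since $H\not\equiv0$, the area constraint is nondegenerate. So the graph function $u$ of §2.2 is critical for $\int(G(H)+\mu)J$, with $\mu$ as stated. By symmetry it is also critical under non-invariant variations. Put $q=pJ$. By (2),

$$\int_{\hat\Gamma}q\,(a^{ij}\nabla^2_{ij}\varphi-\varphi)=\int_{\hat\Gamma}(B\cdot\nabla\varphi+B_0\varphi)\qquad(\varphi\in W^{2,4}), \tag{13}$$

where $|B|+|B_0|\le C(1+|\nabla^2u|)^4$.

The coefficients $a^{ij}$ are continuous, so $a^{ij}\nabla^2_{ij}-1:W^{2,\ell}\to L^\ell$ is an isomorphism for $1<\ell<\infty$. If the right side of (13) is bounded by $C\|\varphi\|_{W^{2,\ell}}$, duality therefore gives $q\in L^{\ell'}$. For $\varepsilon>0$ this implies $H\in L^{3\ell'}$, and then $u\in W^{2,3\ell'}$ by (2). We apply this three times.

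- Initially $B,B_0\in L^1$. Every $\ell>2$ is allowed, so $u\in W^{2,16/3}$.
- Then $B,B_0\in L^{4/3}$. Since $W^{2,4/3}\subset W^{1,4}$, we get $u\in W^{2,12}$.
- Then $B,B_0\in L^2$. Every $\ell>1$ is allowed, so $u\in W^{2,r}$ for all $r<\infty$.

For $\varepsilon=0$, the last conclusion follows directly from $H\in L^\infty$.

Now $a^{ij}\in W^{1,r}$ for all $r<\infty$, and (13) can be rewritten as

$$\int q\,\big(\nabla_i(a^{ij}\nabla_j\varphi)-\varphi\big)=\int(\tilde B\cdot\nabla\varphi+B_0\varphi),$$

with $\tilde B,B_0$ in every $L^r$. This equation has a solution in $W^{1,2}\cap C^{0,\gamma}$. That solution equals $q$, because the operator on the left maps $W^{2,4}$ onto a set containing all smooth functions. So $H\in C^{0,\gamma}$, and Schauder theory for the Neumann problem gives $u\in C^{2,\gamma}(\Gamma)$.

Suppose $u\in C^{k,\gamma}(\Gamma)$ with $k\ge2$. Then $a^{ij}\in C^{k-1,\gamma}$ and $\tilde B,B_0\in C^{k-2,\gamma}$. Schauder theory for the conormal problem gives $q\in C^{k-1,\gamma}(\Gamma)$. Since $G'$ has a smooth inverse, $H\in C^{k-1,\gamma}$, and so $u\in C^{k+1,\gamma}(\Gamma)$. This proves smoothness.

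Admissible normal speeds satisfy $\partial_n\varphi=h^S(\nu,\nu)\varphi$ [AK, Section 1]. The first variation is

$$\int_\Sigma\big(-\Delta p-|A|^2p+HG+\mu H\big)\varphi+\int_{\partial\Sigma}(\varphi\,\partial_np-p\,\partial_n\varphi).$$

This gives (12), since $\frac12H^2p-HG=\varepsilon H^5$. Equivalently,

$$\Delta p+Qp=0,\qquad Q=|A^\circ|^2+\frac{\varepsilon H^4-\mu}{\frac12+4\varepsilon H^2}. \tag{14}$$

We have $p\ge0$ and $p\not\equiv0$. The strong maximum principle and Hopf's lemma give $p>0$ up to the boundary. ∎

Consider any solution of (12) with $H>0$, and assume $\mu\ge0$ or $\varepsilon=0$. Then $Q\ge|A^\circ|^2-2\mu$. Multiplying (14) by $\zeta^2/p$ and integrating by parts gives

$$\int_\Sigma|A^\circ|^2\zeta^2+\int_{\partial\Sigma}h^S(\nu,\nu)\zeta^2\le\int_\Sigma|\nabla\zeta|^2+2\mu\int_\Sigma\zeta^2. \tag{15}$$

For $\varepsilon=0$, equation (12) is (1) with $\alpha=2\mu$.

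## 6. Uniform estimates

**Lemma 7.** *Let $f_k\in\mathcal M$ be connected solutions of (12) with nonempty boundary and $H>0$, for parameters $\varepsilon_k\ge0$ and $\mu_k$. Let $R_k=\max|A|=|A|(x_k)$. Suppose that $R_k\to\infty$ and $\mu_k/R_k^2\to0$. Suppose also that, for every $r$, the integral of $|A^\circ|^2$ over the intrinsic ball of radius $r/R_k$ about $x_k$ tends to zero.*

*Then a subsequence of $R_k(f_k-f_k(x_k))$ converges in $C^2$, after reparametrization, to a round half-sphere. In particular, $\mathcal W(f_k)\to2\pi$ along it. If all $\varepsilon_k=0$, the convergence is smooth.*

*Proof.* After rescaling, $|A|\le1$. So the surfaces are locally graphs with uniform $C^{1,1}$ bounds over disks of a fixed size. Near the boundary we use half-disks in Fermi coordinates, with a Neumann condition.

The rescaled potential in (14) is bounded, because $|Q|\le C|A|^2+2|\mu_k|$. In the weak formulation, we convert the Robin boundary term into an interior term by the divergence theorem, and then reflect evenly. This gives a divergence-form equation for $p$ with uniformly bounded coefficients. The Harnack and De Giorgi–Nash estimates bound the local Hölder seminorm of $\log p$.

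Since $d\log G'(H)/d\log H\ge1$, the same bound holds for $\log H$. The rescaled $H$ is bounded, so it is bounded in $C^{0,\gamma}$. Schauder estimates give uniform local $C^{2,\gamma}$ bounds.

A subsequence therefore converges in $C^2_{\rm loc}$ to a complete connected surface, possibly with boundary meeting a plane orthogonally. The limit has $A^\circ=0$, and $|A|=1$ at the base point. So it is a round sphere or half-sphere.

The limit is compact and $\Sigma_k$ is connected, so the whole surface converges. Since $\partial\Sigma_k\ne\emptyset$, the limit is a half-sphere. If $\varepsilon_k=0$, alternating Schauder estimates for $H$ and for the graph give smooth convergence. ∎

The next lemma is what bounds the Lagrange multiplier on the whole range $t<a_*$.

**Lemma 8.** *Assume (C). Let $E_k\in\mathcal C$ be smooth and $\delta$-outward minimizing, with bounded Willmore energy and $|\Sigma_k|\to a_\infty\in(0,\infty)$. Then it is impossible that*

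$$\int_{\Sigma_k}\operatorname{div}_{\Sigma_k}X\to0\quad\text{for every }C^1\text{ vector field }X\text{ tangent to }S. \tag{16}$$

*Proof.* Assume (16). Pass to a subsequence so that $E_k\to E$ in $L^1$ and the area measures converge to a measure $m$. Let $K\subset\overline\Omega$ be the union of $\operatorname{spt}m$ and the essential support of $1_E$. Put

$$d=\operatorname{dist}(\cdot,K),\qquad K_\tau=\Omega\cap\{d<\tau\}.$$

We show that $P(K_\tau)$ is constant for small $\tau$, and that this contradicts strict convexity.

**Step 1: bounds for $K_\tau$.** For $x\in\Omega\setminus\overline{E_k}$, a nearest point $y\in\overline{E_k}$ lies on $\Sigma_k$, by convexity. It cannot lie on $\partial\Sigma_k$, because moving along $\Sigma_k$ in the direction $-n(y)$ would decrease the distance.

So $x=y+r\nu(y)$. The Jacobian of this normal map at $(y,r)$ is at most $(1+rH/2)^2$. Hence, for $\tau\le1$, the $\tau$-neighborhood of $E_k$ in $\Omega$ adds volume at most $\tau|\Sigma_k|+C\tau^2$. For each $\eta>0$, the set $K$ lies within distance $\eta$ of $E_k$ when $k$ is large. By the coarea formula,

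$$\operatorname{vol}(K\setminus E)+\int_0^\tau P(K_r)\,dr=\operatorname{vol}(K_\tau\setminus E)\le a_\infty\tau+C\tau^2. \tag{17}$$

In particular $\operatorname{vol}(K\setminus E)=0$, and (10) gives $\operatorname{vol}(\Omega\setminus K)\ge\delta$. Fix a small $\tau_0\in(0,\sup_\Omega d)$. For $0<\tau<\tau_0$ and large $k$, outward minimization gives

$$P(E_k)\le P(E_k\cup K_\tau)\le P(K_\tau)+|\Sigma_k\cap\{d\ge\tau\}|.$$

The last term tends to zero. Therefore

$$P(K_\tau)\ge a_\infty\qquad(0<\tau<\tau_0). \tag{18}$$

**Step 2: $d$ is superharmonic in $\Omega\setminus K$.** This is a free boundary version of the maximum principle for stationary varifolds (compare [Wh2]).

The function $d$ is locally semiconcave off $K$. So it suffices to show $\Delta d(x)\le0$ at points $x\in\Omega\setminus K$ where $d$ has a second-order Taylor expansion. Suppose instead that $\Delta d(x)>0$.

Let $y\in K$ be a nearest point and put $e=(x-y)/|x-y|$. Then $\nabla d(x)=e$ and $D^2d(x)(e,e)=0$. Also $y\in\operatorname{spt}m$, since $1_E$ is locally constant on $\overline\Omega\setminus\operatorname{spt}m$.

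For $y+h\in K$ we have $d(x+h)\le d(x)$. Define

$$\psi(y+h)=e\cdot h+\tfrac12\big(D^2d(x)-\eta I\big)(h,h),$$

with $\eta>0$ small. Then $\psi|_K$ has a strict local maximum $0$ at $y$, and $D^2\psi$ has positive trace on $e^\perp$. For large $c_1$, the function $\varphi=\psi+c_1\psi^2$ still has a strict local maximum on $K$ at $y$. Moreover, $D^2\varphi(y)$ has positive trace on every 2-plane.

If $y\in S$, we modify $\varphi$ so that its gradient is tangent to $S$. Extend $g=-\partial_n\varphi|_S$ constantly along normal lines. It is positive near $y$, because $x\in\Omega$. Replace $\varphi$ by

$$\varphi-gs+c_2s^2,$$

where $s$ is the inward signed distance to $S$. The new function has zero normal derivative on $S$, and it is at most the old one on $\overline\Omega$ near $y$. Its Hessian at $y$ has changed by

$$-gD^2s-(dg\otimes ds+ds\otimes dg)+2c_2\,ds\otimes ds\ \ge\ -\frac{|dg|^2}{2c_2}I,$$

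since $D^2s\le0$. For large $c_2$, both the strict maximum and the trace condition persist.

Now take $X=\zeta\,\chi(\varphi)\nabla\varphi$. Here $\zeta$ is a cutoff with small support that equals $1$ near $y$. The function $\chi\ge0$ is smooth and nondecreasing, with $\chi(0)>0$, and is chosen so that $\chi(\varphi)=0$ on $K\cap\operatorname{spt}\nabla\zeta$.

The field $X$ is tangent to $S$. The minimum of $\operatorname{div}_TX$ over 2-planes $T$ is continuous, nonnegative on $K$, and positive at $y\in\operatorname{spt}m$. This contradicts (16).

**Step 3: the contradiction.** For $0\le\eta\in C_c^\infty(0,\tau_0)$, apply the Gauss–Green formula to the $BV$ field $\eta(d)\nabla d$:

$$\int\eta'(\tau)P(K_\tau)\,d\tau=-\int_\Omega\eta(d)\,\Delta d+\int_S\eta(d)\langle\nabla d,n\rangle. \tag{19}$$

The first term on the right is nonnegative by Step 2. Every limit of $\nabla d$ at a point $x\in S\setminus K$ has the form $(x-y)/d(x)$, with $y\in K$ a nearest point. So (8) shows that the boundary trace satisfies $\langle\nabla d,n\rangle\ge\kappa_-d/2$.

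Hence $P(K_\tau)$ is essentially nonincreasing. By (17) and (18), it equals $a_\infty$ almost everywhere on $(0,\tau_0)$. Both terms on the right of (19) therefore vanish.

Thus $\{0<d<\tau_0\}$ does not meet $S$, and $d$ is harmonic on its intersection with $\Omega$. Since $|\nabla d|=1$, the level set $\Omega\cap\{d=\tau_0/2\}$ is a nonempty compact minimal surface without boundary in $\mathbb R^3$. This is impossible. ∎

**Proposition 9.** *Let $E_k\in\mathcal C$ be smooth and $\delta$-outward minimizing, with $\Sigma_k$ connected and $H>0$. Suppose they solve (12) with $\varepsilon_k\in[0,1]$ and $\mu_k\ge0$. If $|\Sigma_k|\le t$ and $\mathcal W_{\varepsilon_k}(E_k)\le w<2\pi$, then $\mu_k$ and $\max_{\Sigma_k}|A|$ are bounded.*

*Proof.* **The multiplier.** By (5) and (7), the areas are bounded away from zero. Since $pH\le4G$ and $p\le4G+\frac92$, we have $\int p(1+H)\le C$. Also $\int H\le C$.

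Fix a smooth $v>0$ on $\mathbb R^3$ with $\partial_nv\le-|h^S|v$ on $S$. Multiply (12) by $v$ and integrate by parts. The boundary term $\int_{\partial\Sigma}p\,(h^S(\nu,\nu)v-\partial_nv)$ is nonnegative, and $|\Delta_\Sigma v|\le C(1+H)$. So $\int p|A^\circ|^2\le C(1+\mu_k)$. By Cauchy–Schwarz,

$$\int_{\Sigma_k}p|A|\le C(1+\sqrt{\mu_k}).$$

Under the flow of an ambient field $X$, the mean curvature changes at rate $O(|DX||A|+|D^2X|)$. The area element changes at rate $O(|DX|)$. For a smooth invariant field $X$ on $M$, criticality therefore gives

$$\mu_k\Big|\int_{\Sigma_k}H\langle X,\nu\rangle\Big|\le C_X\int_{\Sigma_k}\big(p(1+|A|)+G\big)\le C_X(1+\sqrt{\mu_k}).$$

Suppose $\mu_k\to\infty$ along a subsequence. Then $\int H\langle X,\nu\rangle\to0$ for all such $X$. These fields are uniformly dense among the continuous fields tangent to $S$, and $\int H\le C$. So (16) holds.

In case (C), this contradicts Lemma 8. In case (S), (5) puts a subsequence inside a ball of radius $C\sqrt t$ about some $\xi\in S$. There $\operatorname{div}_{\Sigma_k}X_\xi\ge1$ by (3), which contradicts (16). Thus $\mu_k$ is bounded.

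**The curvature.** In (15), use the logarithmic cutoff that equals $1$ on $B_r(x)$ and $0$ outside $B_{\sqrt r}(x)$. By (10),

$$\int|\nabla\zeta|^2\le\frac{C}{|\log r|},\qquad\int\zeta^2\le Cr.$$

By (4), the boundary term is $O(\sqrt r)$. So for small $r$,

$$\int_{\Sigma_k\cap B_r(x)}|A^\circ|^2\le\frac{C}{|\log r|},$$

uniformly in $k$ and $x$. If $\max|A|$ were unbounded, Lemma 7 would give $\mathcal W(\Sigma_k)\to2\pi$ along a subsequence. This contradicts $w<2\pi$. ∎

**Proposition 10.** *For $0<a<t$, the infimum $m_0(a)$ is attained by a smooth $\delta$-outward minimizing set. Every smooth minimizer satisfies the conclusions of Lemma 6, after possibly passing to its complement.*

*Proof.* By (9), $m_\varepsilon(a)\le w<2\pi$ for some $w$ and all small $\varepsilon>0$. Take the $\delta$-outward minimizing minimizers from Section 4. By Lemma 6 and Proposition 9, their curvatures stay bounded as $\varepsilon\to0$.

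Lemma 5 gives a $\delta$-outward minimizing limit with area at most $a$, bounded $H\ge0$, and $\mathcal W\le\lim m_\varepsilon(a)=m_0(a)$. It is smooth by Lemma 6.

For any smooth minimizer, Lemma 3 gives $\frac14\int H^2=m_0(a)\le\frac14\int H_+^2$ for one choice of side. So $H\ge0$, and Lemma 6 applies. ∎

## 7. Proof of Theorem B

**Part 1.** It suffices to consider a sequence of such solutions with $a=2\pi\lambda^2\to0$, and to identify the members of a subsequence. Constants may depend on $\Lambda$.

By (5), the boundary length and the diameter are $O(\lambda)$. By (7), $\mathcal W\ge\pi$. So $H\not\equiv0$, and the maximum principle gives $H>0$.

Vary by $X_\xi$, where $\xi$ is a boundary point of the surface. The Euclidean dilation $x-\xi$ does not change $\mathcal W$, and $\operatorname{div}_\Sigma X_\xi\ge1$. So criticality and (3) give

$$|\alpha|a\le C\int_\Sigma\big(\lambda|A|^2+|H|\big)\le C\lambda\Big(1+\int_\Sigma|A^\circ|^2\Big).$$

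On the other hand, (15) with $\zeta=1$ gives $\int|A^\circ|^2\le|\alpha|a+C\lambda$. Combining the two,

$$|\alpha|a+\int_\Sigma|A^\circ|^2\le C\lambda.$$

Also $a\max|A|^2\ge2\mathcal W\ge2\pi$. So Lemma 7 applies.

Now let $\xi$ be the point of $S$ nearest to the centroid. In the graph chart at $\xi$, dilated by $1/\lambda$, the surfaces converge smoothly to the unit half-sphere centered at the origin. By (AK3), they eventually equal $\phi^{\xi,\lambda}$. By (AK2), $\xi$ is critical.

**Part 2.** Let $a=2\pi\lambda^2$ be small. By Proposition 10, smooth minimizers for $m_0(a)$ exist. By part 1, each is a disk $\phi^{\xi,\lambda'}$ with $\lambda'\le\lambda$.

Compare it with the disk of parameter $\lambda$ at a maximum point of $H^S$. By (AK1),

$$H^S(\xi)\lambda'\ge\lambda\max H^S-C\lambda^2.$$

Thus $H^S(\xi)\ge\frac12\max H^S>0$. Since $\overline{\mathcal W}$ is $C^1$, the function $\overline{\mathcal W}(\xi,\cdot)$ is strictly decreasing on $[0,\lambda]$ when $\lambda$ is small. Minimality forces $\lambda'=\lambda$. Hence $m_0(a)=\min_S\overline{\mathcal W}(\cdot,\lambda)$.

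Finally, any $f\in\mathcal M$ with area $a$ and $\mathcal W(f)\le m_0(a)$ bounds a set in $\mathcal C$, by Lemma 1. It is therefore one of these minimizers. ∎

## 8. Proof of Theorem A

**Part 1.** Given $a<a_*=\omega$, choose $t\in(a,\omega)$ and apply Proposition 10. For any smooth minimizer for $m_0(a)$, inequality (15) with $\zeta=1$ reads

$$\alpha|\Sigma|\ge\int_\Sigma|A^\circ|^2+\int_{\partial\Sigma}h^S(\nu,\nu)>0. \tag{20}$$

So $\alpha>0$, and the constraint is active: $|\Sigma|=a$. Hence $\beta(a)=m_0(a)$ is attained. Every minimizer for $\beta(a)$ also minimizes for $m_0(a)$, so it has the stated properties.

**Part 2.** The function $m_0$ is nonincreasing. If $m_0(a')=m_0(a)$ with $a'<a$, there would be a minimizer for $m_0(a)$ with inactive constraint. We have just excluded this, so $\beta$ is strictly decreasing.

A minimizer of area $a$ has $H\not\equiv0$. It can therefore be deformed in $\mathcal C$ to have area $a+\tau$, for small $\tau$ of either sign. By (1),

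$$\beta(a+\tau)\le\beta(a)-\tfrac12\alpha\tau+o(\tau). \tag{21}$$

This gives upper semicontinuity. If $a_k\to a$, choose minimizers by Proposition 10 with a common $t$ and $\delta$. Proposition 9 and Lemma 5 then give $\beta(a)\le\liminf\beta(a_k)$. So $\beta$ is continuous.

By (5), (7) and (9), $\beta(a)\to2\pi$ as $a\to0$.

By Corollary 4 and its proof, there is a minimal surface of area $a_*$, and it is unstable. Smooth invariant functions are dense in $W^{1,2}(\Gamma)$, so some variation within $\mathcal C$ has negative second variation of area. Along it, the area tends to $a_*$ from below and $\mathcal W\to0$. Hence $\beta(a)\to0$ as $a\uparrow a_*$.

**Part 3.** By orthogonality, the geodesic curvature of $\partial\Sigma$ is $h^S(T,T)$, where $T$ is its unit tangent. The Gauss–Bonnet theorem gives

$$2\pi\chi(\Sigma)=\mathcal W-\tfrac12\int_\Sigma|A^\circ|^2+\int_{\partial\Sigma}h^S(T,T). \tag{22}$$

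Put $\theta=\min\{1,3\kappa_-/(2\kappa_+)\}$. For a minimizer, (20), (22) and (7) with $C_0=\kappa_+$ give

$$2\pi\chi(\Sigma)\ge\mathcal W+\tfrac32\kappa_-L-\tfrac12\alpha a\ge2\pi\theta-\tfrac12\alpha a.$$

So a minimizer that is not a disk has $\alpha a/2\ge2\pi\theta$. Wherever $\beta$ is differentiable, (21) shows that $\beta'(a)=-\alpha/2$ for every minimizer.

By Theorem B, all minimizers are disks for $a<a_0$, with some $a_0>0$. Let $\mathcal N$ be the set of $a\in[a_0,a_*)$ at which either $\beta$ is not differentiable or $-a\beta'(a)\ge2\pi\theta$. Outside $\mathcal N$ all minimizers are disks, and

$$2\pi\theta\int_{\mathcal N}\frac{da}a\le\int_0^{a_*}(-\beta')\,da\le2\pi.$$

Suppose $\Omega=-\Omega$ and $\Sigma$ is a minimizing disk. Then $-\Sigma$ is also one. If $\Sigma=-\Sigma$, Brouwer's theorem gives $0\in\Sigma$. The mean curvature vector would vanish there by symmetry, contrary to part 1. So the two disks are distinct.

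Finally, let $\Omega$ be the unit ball. The divergence theorem gives

$$L=2|\Sigma|-\int_\Sigma H\langle x,\nu\rangle.$$

For a minimal surface, this and (7) give $|\Sigma|\ge\pi$, with equality for an equatorial disk. So $a_*=\pi$.

For $\vartheta\in(0,\pi/2)$, write $c=\cos\vartheta$ and $s=\sin\vartheta$. The spherical cap of radius $R=c/s$ orthogonal to $S$ has energy $W_0=2\pi(1-c)$ and area $R^2W_0$. These areas cover $(0,\pi)$. A minimizer with the same area has $\mathcal W\le W_0$ and $L\le2a+2\sqrt{a\mathcal W}$. Therefore

$$\mathcal W+L\le W_0(1+2R+2R^2)=2\pi\,\frac{1+c^2+2sc}{1+c}\le3\pi.$$

The last inequality is $4sc+2c^2\le1+3c$. For $c\le\frac12$ the left side is at most $5c$, and for $c\ge\frac12$ it is at most $2+2c^2$. Each bound suffices on its range.

Reflect $\Sigma$ by inversion in $S$. The union is a closed connected embedded $C^{1,1}$ surface in $\mathbb S^3=\mathbb R^3\cup\{\infty\}$. By conformal invariance and (22), its Willmore energy is

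$$\int_\Sigma|A^\circ|^2+4\pi\chi(\Sigma)=2(\mathcal W+L)\le6\pi<2\pi^2.$$

Marques and Neves [MN] proved that smooth closed embedded surfaces of positive genus have energy at least $2\pi^2$. By $W^{2,2}$ approximation, the same holds for $C^{1,1}$ surfaces. So the double is a sphere, and $\Sigma$ is a disk. ∎

## References

[AK] R. Alessandroni, E. Kuwert, *Local solutions to a free boundary problem for the Willmore functional*, Calc. Var. PDE 55 (2016); arXiv:1408.6670.

[CL] G. Chambers, Y. Liokumovich, *Existence of minimal hypersurfaces in complete manifolds of finite volume*, Invent. Math. 219 (2020).

[DRSS] A. Dall'Acqua, F. Rupp, R. Schätzle, M. Schlierf, *Stability of the free boundary Willmore problem*, arXiv:2601.18388.

[F] K. Falconer, *Continuity properties of k-plane integrals and Besicovitch sets*, Math. Proc. Cambridge Philos. Soc. 87 (1980).

[FS] D. Fischer-Colbrie, R. Schoen, *The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature*, Comm. Pure Appl. Math. 33 (1980).

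[GLWZ] Q. Guang, M. Li, Z. Wang, X. Zhou, *Min-max theory for free boundary minimal hypersurfaces II: general Morse index bounds and applications*, arXiv:1907.12064.

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[GWZ] R. Gao, Z. Wang, M. Zhu, *Compactness of branched conformal immersions with free boundary*, arXiv:2611.25720.

[HI] G. Huisken, T. Ilmanen, *The inverse mean curvature flow and the Riemannian Penrose inequality*, J. Differential Geom. 59 (2001).

[KL] E. Kuwert, T. Lamm, *Reflection of Willmore surfaces with free boundaries*, arXiv:1906.05720.

[La] J. Langer, *A compactness theorem for surfaces with $L_p$-bounded second fundamental form*, Math. Ann. 270 (1985).

[LMS] T. Lamm, J. Metzger, F. Schulze, *Foliations of asymptotically flat manifolds by surfaces of Willmore type*, Math. Ann. 350 (2011).

[Me] J.-H. Metsch, *On the area-preserving Willmore flow of small bubbles sliding on a domain's boundary* (2022); *On the conditional existence of foliations by CMC and Willmore type half-spheres*, arXiv:2302.01085.

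[Mi] T. Miura, *A diameter bound for compact surfaces and the Plateau–Douglas problem*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 23 (2022).

[MN] F. C. Marques, A. Neves, *Min-max theory and the Willmore conjecture*, Ann. of Math. 179 (2014).

[Si] D. Simmons, *Regularity of almost-minimizers of Hölder-coefficient surface energies*, arXiv:2008.06150.

[V] A. Volkmann, *A monotonicity formula for free boundary surfaces with respect to the unit ball*, Comm. Anal. Geom. 24 (2016).

[Wa] Z. Wang, *Min-max minimal hypersurface in manifolds with convex boundary and Ric ≥ 0*, arXiv:1709.03672.

[Wh1] B. White, *The size of the singular set in mean curvature flow of mean-convex sets*, J. Amer. Math. Soc. 13 (2000).

[Wh2] B. White, *The maximum principle for minimal varieties of arbitrary codimension*, Comm. Anal. Geom. 18 (2010).
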